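# Real zeros of quadratic Dirichlet $L$-functions and derivatives of symplectic ratios

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that for more than 86% of odd square-free $d$ the function $L(s,\chi_{-8d})$ is positive on the whole segment $0<s\le1$. The same holds for $L(s,\chi_{8d})$. The previous proportion, due to Conrey and Soundararajan, was 20%. The proof differentiates a mollified ratio with respect to a real shift, a step that resembles a random matrix calculation of Alvarez and Snaith.

## I. Introduction

It is conjectured that the $L$-function of a real primitive character has no zero in $0<s<1$. This combines the real case of the Generalised Riemann Hypothesis (GRH) with Chowla's conjecture [4] that $L(\frac12,\chi)\neq0$. Positivity of the Fekete polynomial would be sufficient, but Baker and Montgomery [2] showed that it fails for almost all discriminants; see also Klurman, Lamzouri and Munsch [9]. The recently announced zero-free half-plane $\Re s>11/12$ [10] concerns the other end of the segment, and we do not use it.

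For the single point $s=\frac12$, Soundararajan [13] proved that $L(\frac12,\chi_{8d})\ne0$ for at least $7/8$ of odd square-free $d$. On GRH, Özlük and Snyder [11] obtained a non-vanishing proportion of $15/16$. For the whole segment, the best unconditional result known to us is the following.

**Theorem 1** (Conrey and Soundararajan [6]). *For all large $x$, at least 20% of the odd square-free $d\le x$ satisfy $L(\sigma,\chi_{-8d})>0$ for $0\le\sigma\le1$.*

This leaves open whether the conjecture holds even for a majority of the family. We show that it does, with a proportion close to the one known at the central point.

A related calculation appears in the work of Alvarez and Snaith [1] on $USp(2N)$, the group which models this family. They differentiate an average of ratios of characteristic polynomials with respect to shifts of size $1/N$. They find that the scaled logarithmic derivative has small variance at real points near the symmetry point, and then apply Chebyshev's inequality. Like them we work with ratios at shifts of this size, but for $L$-functions, with a mollifier in place of the denominator. The variance of the derivative then controls a whole segment at once.

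**Theorem 2.** *Fix $\nu\in\{1,-1\}$. As $x\to\infty$, the proportion of odd square-free $d\le x$ such that $L(\sigma,\chi_{8\nu d})>0$ for all $0<\sigma\le1$ is at least*
$$\frac{15}{16}-\frac{5\sqrt2}{6}+\frac{5\sqrt7}{12}+o(1)=0.8613\ldots+o(1).$$

**Theorem 3.** *Fix $\nu\in\{1,-1\}$ and $a\ge0$, and put*
$$\rho(a)=\frac{\sinh a-a}{\sinh2a-2a},\qquad\rho(0)=\frac18 .$$
*As $X\to\infty$, the proportion of odd square-free $d\in(X,2X]$ for which $L(s,\chi_{8\nu d})$ has a zero in $[\frac12+\frac a{\log X},1]$ is at most*
$$\frac{\rho(a)}2+\frac{5\sqrt2}{6}\Big(1-\sqrt{1-\rho(a)}\Big)+o(1).$$

Theorem 2 follows from the case $a=0$ by summing over dyadic ranges and using the functional equation and $L(1,\chi)>0$. The full conjecture remains open. As in [6] and [13], we treat only discriminants divisible by 8.

Section II explains the constants and Section III collects the results we quote. Section IV evaluates a twisted second moment, and Section V turns it into mollified moments. Theorem 3 is proved in Section VI. Section VII checks our formulae at the central point.

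## II. Interpretation of the results

Put $N=\log X$. At each real point $\frac12+a/N$ we multiply the $L$-function by a mollifier chosen for that point, and call the product $1-E_d(a)$. The mean square of $E_d(a)$ is asymptotically $\rho(a)$, which is at most $\frac18$ and decays like $e^{-a}$. Its small size reflects the repulsion of zeros from the symmetry point that drives the symplectic results of [1].

A real zero forces $E_d(a)=1$ for some $a$. If $E_d(a)$ were a fixed random variable times $\sqrt{\rho(a)}$, the whole segment would cost no more than its endpoint, namely $\frac18$. The second moment of $E_d'(a)$ measures how far this is from the truth, and it raises the cost only to $0.1387$.

The proof of Theorem 1 uses Selberg's form of the argument principle [12]. That method also counts complex zeros in a box, and it needs one mollifier for the whole box. Staying on the real line removes both restrictions.

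The inequality we use in its place is of a classical kind, due to Whittle [14] in probability and Gallagher [7] in number theory. Section IV follows the method of [13] and [6], with Young's device [15] of a test function vanishing at unwanted poles. We include the proof because we need mollifiers that are independent of the shifts. Deriving mollified moments from a ratios formula follows Conrey and Snaith [5], and the matrix formula is in [3].

## III. Preliminaries

Fix $\nu=\pm1$. For odd $d>0$ we abbreviate $\chi_d=\left(\frac{8\nu d}{\cdot}\right)$, and put
$$L_d(z)=L(\tfrac12+z,\chi_d),\qquad \xi_d(z)=d^{z/2}\gamma(z)L_d(z),\qquad
\gamma(z)=\Big(\frac8\pi\Big)^{z/2}\frac{\Gamma(\frac{2-\nu}4+\frac z2)}{\Gamma(\frac{2-\nu}4)} .$$
For square-free $d$, the function $\xi_d$ is entire and even.

Fix a smooth $\Phi\ge0$, supported in $[1,2]$ and not identically zero. Write $\check\Phi(s)=\int\Phi(y)y^{s-1}dy$. We denote by $\langle\cdot\rangle$ the average over odd square-free $d$ with weight $\Phi(d/X)$. The total weight is asymptotic to $\frac4{\pi^2}X\check\Phi(1)$. Throughout, $N=\log X$ and $\varepsilon>0$ is arbitrarily small. In error terms $\varepsilon$ may change from line to line.

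**Lemma 3.1** (Heath-Brown [8, Corollary 2 and Theorem 2]; see also [13, Section 2]). *Let $k$ run over square-free integers with $|k|\le K$. If $|b_l|\le1$ and $\frac12\le\Re s\le\frac34$, then*
$$\sum_k\Big|\sum_{l\le U,\ l\text{ odd}}\frac{b_l}{\sqrt l}\Big(\frac kl\Big)\Big|^2\ll(KU)^\varepsilon(K+U),\qquad
\sum_k\big|L\big(s,(\tfrac{4k}\cdot)\big)\big|^4\ll K^{1+\varepsilon}|s|^2 .$$

For odd $n$ let
$$G_k(n)=\Big(\frac{1-i}2+\Big(\frac{-1}n\Big)\frac{1+i}2\Big)\sum_{b\bmod n}\Big(\frac bn\Big)e^{2\pi ibk/n}.$$

**Lemma 3.2** (Soundararajan [13, Lemmas 2.3 and 2.6]). *The function $G_k(n)$ is multiplicative in $n$. Let $p^h\,\|\,k$, with $h=\infty$ if $k=0$, and let $m\ge1$. Then*
$$G_k(p^m)=\begin{cases}\varphi(p^m)&m\le h,\ m\text{ even},\\ -p^h&m=h+1\text{ even},\\ \big(\frac{kp^{-h}}p\big)p^{h+1/2}&m=h+1\text{ odd},\\0&\text{otherwise.}\end{cases}$$
*For smooth $F$ with compact support in $(0,\infty)$ and odd $n$,*
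$$\sum_{m\text{ odd}}\chi_m(n)F(q^2m)=\frac1{2q^2n}\sum_{k\in\mathbb Z}(-1)^kG_k(n)\int_0^\infty F(y)\,(\cos+\nu\sin)\Big(\frac{\pi ky}{q^2n}\Big)dy .$$

The case $\nu=-1$ follows from the case $\nu=1$ because $\left(\frac{-1}n\right)G_k(n)=G_{-k}(n)$. For $k\ne0$, Mellin inversion writes the last integral as
$$\frac1{2\pi i}\int_{(2)}\check F(1-t)\,C_k(t)\Big(\frac{q^2n}{\pi|k|}\Big)^tdt,\qquad C_k(t)=\Gamma(t)\Big(\cos\frac{\pi t}2+\nu\operatorname{sgn}(k)\sin\frac{\pi t}2\Big).\tag{1}$$

For odd primes $p$, let $f(p)$ be a random variable equal to $0$ with probability $\frac1{p+1}$, and otherwise equal to $\pm1$ with equal probability. For odd $l$, with the convention $0^0=1$, put
$$B_{l,p}(z_1,z_2)=\mathbb E\,\frac{f(p)^{v_p(l)}}{(1-f(p)p^{-1/2-z_1})(1-f(p)p^{-1/2-z_2})},\qquad B_l=\prod_{p>2}B_{l,p}.$$
Suppose $\Re z_1,\Re z_2\ge-\theta$, where $0\le\theta\le\frac15$. For $p\nmid l$,
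$$B_{l,p}=1+p^{-1-2z_1}+p^{-1-2z_2}+p^{-1-z_1-z_2}+O(p^{-2+4\theta}).$$
For $p\mid l$, the factor is $O(1)$ if $v_p(l)$ is even and $O(p^{-1/2+\theta})$ if $v_p(l)$ is odd. Hence
$$B_l(z_1,z_2)=\zeta(1+2z_1)\zeta(1+2z_2)\zeta(1+z_1+z_2)\tilde B_l(z_1,z_2),\qquad\tilde B_l\ll l^\varepsilon l_0^{-1/2+\theta}.\tag{2}$$
Here $\tilde B_l$ is holomorphic, and $l_0$ is the square-free integer for which $l/l_0$ is a square. We will also use
$$\sum_{l\le Y}l^{-1/2}l_0^{-1/2+\theta}\ll Y^{\theta+\varepsilon}.\tag{3}$$

## IV. The twisted second moment

Let $1\le Y\le X$. Let $T(d)=\sum c_l\,l^{-1/2}\chi_d(l)$, summed over odd $l\le Y$, where $|c_l|\le1$. Put
$$R(z_1,z_2)=\frac4{\pi^2}X^{1+\frac{z_1+z_2}2}\,\check\Phi\Big(1+\frac{z_1+z_2}2\Big)\gamma(z_1)\gamma(z_2)\sum_l\frac{c_l}{\sqrt l}B_l(z_1,z_2).$$

**Proposition 4.1.** *Fix $r>0$. Suppose that $|\Re\alpha|,|\Re\beta|\le r/N$, that $|\alpha|,|\beta|\le2$, and that $|\alpha|,|\beta|,|\alpha\pm\beta|\ge1/N$. Then*
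$$\sum_d\mu^2(2d)\Phi\Big(\frac dX\Big)\xi_d(\alpha)\xi_d(\beta)T(d)=\sum_{z_1=\pm\alpha,\ z_2=\pm\beta}R(z_1,z_2)+O\big(X^{1+\varepsilon}(Y/X)^{1/8}\big).$$

*Proof.* Let
$$\Omega(u)=e^{u^2}\Big(1-\frac{u^2}{\alpha^2}\Big)\Big(1-\frac{u^2}{\beta^2}\Big)\Big(1-\frac{4u^2}{(\alpha+\beta)^2}\Big).$$
The polynomial factors cost only $N^6\ll X^\varepsilon$ in our estimates. Write $z_1=\alpha+u$ and $z_2=\beta+u$, and for every odd $d$ define
$$A_d(\alpha,\beta)=\frac1{2\pi i}\int_{(3)}\xi_d(z_1)\xi_d(z_2)\,\Omega(u)\frac{du}u .$$
For square-free $d$, moving the contour to $\Re u=-3$ gives
$$\xi_d(\alpha)\xi_d(\beta)=A_d(\alpha,\beta)+A_d(-\alpha,-\beta).$$
We average the first term. Write $\mu^2(d)=\sum_{q^2\mid d}\mu(q)$, and split the sum at $Z=(X/Y)^{1/8}$.

**Step 1: the terms $q>Z$.** Here $d=d_0j^2$ with $d_0$ square-free and $j>Z$. Move $u$ to $\Re u=\varepsilon$. The Euler factors at the primes dividing $j$ are $O(X^\varepsilon)$. Hölder's inequality and Lemma 3.1 bound the contribution by
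$$X^\varepsilon\sum_{Z<j\le\sqrt{2X}}\Big(\frac X{j^2}\Big)^{1/2}\Big(\frac X{j^2}+Y\Big)^{1/2}\ll X^\varepsilon\Big(\frac XZ+\sqrt{XY}\Big),$$
which is admissible.

**Step 2: the zero frequency.** For $q\le Z$, write $d=q^2m$ and expand $L_d(z_1)L_d(z_2)$ as a Dirichlet series in $n=n_1n_2$. Only terms with $(nl,2q)=1$ survive. Apply Lemma 3.2 with modulus $nl$ and $F(y)=\Phi(y/X)y^{(z_1+z_2)/2}$.

The term $k=0$ is supported on square values of $nl$, so we may move $u$ to $\Re u=\varepsilon$. By (3), completing the sum over $q$ costs $O(X^{1+\varepsilon}/Z)$. Since
$$\frac{\varphi(nl)}{2nl}\sum_{(q,2nl)=1}\frac{\mu(q)}{q^2}=\frac4{\pi^2}\prod_{p\mid nl}\frac p{p+1},$$
the result is
$$\frac1{2\pi i}\int_{(\varepsilon)}R(\alpha+u,\beta+u)\,\Omega(u)\frac{du}u .$$
Now move to $\Re u=-\frac18$. The poles of the three zeta factors in (2) are cancelled by zeros of $\Omega$. By (2) and (3) we obtain
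$$R(\alpha,\beta)+O(X^{7/8+\varepsilon}Y^{1/8}).\tag{4}$$

**Step 3: the non-zero frequencies.** Use (1), and put $u=t+v$, $s_1=1+\alpha+v$ and $s_2=1+\beta+v$. These terms equal
$$\sum_{\substack{q\le Z\\q\text{ odd}}}\frac{\mu(q)}{2q^2}\sum_{k\ne0}\frac{(-1)^k}{(2\pi i)^2}\int_{(2)}\!\int_{(1)}\check F(1-t)C_k(t)\Big(\frac{q^2}{\pi|k|}\Big)^t\gamma(z_1)\gamma(z_2)\frac{\Omega(u)}u\sum_{(l,q)=1}c_l\,l^{t-1}H_k(l)\,dv\,dt,\tag{5}$$
where
$$H_k(l)=\sum_{(n_1n_2,2q)=1}\frac{G_k(n_1n_2l)}{\sqrt{n_1n_2l}}\,n_1^{-s_1}n_2^{-s_2},\qquad
\check F(1-t)=X^{1+v+\frac{\alpha+\beta}2}\check\Phi\Big(1+v+\frac{\alpha+\beta}2\Big).$$
The factors $\check\Phi$ and $\Omega$ give rapid decay in both $v$ and $t$, which absorbs all polynomial growth below.

Let $\psi=\big(\frac{4q^2k}\cdot\big)$. For $p\nmid2q$, let $H_{k,p}(m)$ be the Euler factor of $H_k(l)$ when $v_p(l)=m$, and set $H_{k,p}(-1)=0$. Define
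$$\lambda_p(m)=(1-\psi(p)p^{-s_1})(1-\psi(p)p^{-s_2})\big(H_{k,p}(m)-\psi(p)H_{k,p}(m-1)\big),$$
and $\lambda_k(g)=\prod_{p\nmid2q}\lambda_p(v_p(g))$. Telescoping at each prime gives
$$H_k(l)=L(s_1,\psi)L(s_2,\psi)\sum_{g\mid l}\lambda_k(g)\psi(l/g).\tag{6}$$

Suppose $\Re s_i\ge\frac12+\varepsilon$. If $p\mid k$, the bound $|G_k(n)|\le n$ gives $\lambda_p(m)\ll p^{m/2}$. If $p\nmid k$, Lemma 3.2 gives
$$H_{k,p}(0)=1+\psi(p)(p^{-s_1}+p^{-s_2}),\qquad H_{k,p}(1)=\psi(p),\qquad H_{k,p}(m)=0\quad(m\ge2).$$
In this case $\lambda_p(0)=1+O(p^{-1-2\varepsilon})$, and $\lambda_p(m)\ll p^{m/2-1}$ for $m\ge1$. Therefore $\lambda_k(g)$ is holomorphic for $\Re s_i>\frac12$, and
$$\frac{|\lambda_k(g)|}{\sqrt g}\ll|gk|^\varepsilon\,\frac{(k,g^*)}{g^*},\qquad g^*=\prod_{p\mid g}p.\tag{7}$$

Move $v$ to $\Re v=-\frac12+2\varepsilon$. We cross poles only when $k$ is a square, at $v=-\alpha$ and $v=-\beta$. These are treated in Step 4.

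On the new line we claim that, for $|b_l|\le1$ supported on $(l,2q)=1$ and $U\le Y$,
$$\sum_{K\le|k|<2K}\Big|\sum_{l<2U}\frac{b_l}{\sqrt l}H_k(l)\Big|\ll(KX)^\varepsilon|s_1s_2|\,K^{1/2}(K+U)^{1/2}.\tag{8}$$
To prove this, write $k=k_0j^2$ with $k_0$ square-free. Fix $j$ and put $K'=2K/j^2$. By (6), the inner sum equals
$$L(s_1,\psi)L(s_2,\psi)\sum_{g<2U}\frac{\lambda_k(g)}{\sqrt g}\,T_g(k_0),\qquad T_g(k_0)=\sum_{\substack{l<2U/g\\(l,j)=1}}\frac{b_{gl}}{\sqrt l}\Big(\frac{k_0}l\Big).$$
Rankin's trick gives $\sum_{g<2U}(k,g^*)/g^*\ll|kU|^\varepsilon$. We use (7) and apply Cauchy–Schwarz in the pair $(k_0,g)$. By Lemma 3.1, the first factor satisfies
$$\sum_{k_0}|L(s_1,\psi)L(s_2,\psi)|^2\sum_g\frac{(k,g^*)}{g^*}\ll(KX)^\varepsilon|s_1s_2|K'.$$
For the second factor, use $(k,g^*)\le(j,g^*)\sum_{h\mid(k_0,g^*)}h$. Applying Lemma 3.1 to $k_0/h$ gives
$$\sum_{k_0,g}\frac{(k,g^*)}{g^*}|T_g(k_0)|^2\ll(KX)^\varepsilon\sum_g\frac{(j,g^*)}{g^*}\sum_{h\mid g^*}h\Big(\frac{K'}h+\frac Ug\Big)\ll(KX)^\varepsilon(K'+U),$$
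because $h\le g$. Taking square roots and summing over $j$ proves (8).

Now split (5) into dyadic blocks $K\le|k|<2K$, $U\le l<2U$. If $K\le U$, move $t$ to $\Re t=\frac12$. No pole is crossed, since $\Re u$ stays positive. If $K>U$, keep $\Re t=2$. By (8), for each $q$ a block contributes
$$\ll(KX)^\varepsilon q^2X^{1/2}\Big(\frac UK\Big)^{\Re t}U^{-1/2}K^{1/2}(K+U)^{1/2}\ll(KX)^\varepsilon q^2\sqrt{XU}\,\min\Big(1,\frac UK\Big).$$
The total is $O(X^\varepsilon Z^3\sqrt{XY})$, which is admissible.

**Step 4: the square frequencies.** Lemma 3.2 gives, for $m\ge0$,
$$\sum_{h\ge0}\frac{G_{p^{2h}}(p^m)\,p^{m(t-1)}}{p^{2ht}}=\frac1{1-p^{-2t}}\Big[\frac{1_{m=0}}p+\frac12\sum_{x=\pm1}x^m(1+xp^{t-1/2})(1-xp^{-t-1/2})\Big].$$
Indeed, the bracket equals $1$ for $m=0$, equals $1-1/p$ for even $m>0$, and equals $p^{t-1/2}(1-p^{-2t})$ for odd $m$. Consequently
$$\sum_{j\ge1}\frac{(-1)^j}{j^{2t}}\,l^{t-1/2}H_{j^2}(l)=(2^{1-2t}-1)\zeta(2t)\prod_{p\nmid2q}J_p,$$
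where
$$J_p=\frac{1_{p\nmid l}}p+\frac12\sum_{x=\pm1}\frac{x^{v_p(l)}(1+xp^{t-1/2})(1-xp^{-t-1/2})}{(1-xp^{-1/2-z_1})(1-xp^{-1/2-z_2})}.$$
Put $J_p=1$ for $p\mid2q$. The product of the $J_p$ is $\zeta(s_1)\zeta(s_2)$ times an absolutely convergent product. At $v=-\alpha$ we have $z_1=t$ and $s_2=1+\beta-\alpha$, and the residue of $\prod J_p$ is
$$\zeta(s_2)\prod_p(1-p^{-1})(1-p^{-s_2})J_p.\tag{9}$$
At this point, for $p\nmid2q$,
$$J_p=\frac{1_{p\nmid l}}p+\frac1{1-p^{-1-2z_2}}\times\begin{cases}1+p^{-s_2}&v_p(l)\text{ even},\\p^{t-1/2}+p^{-1/2-z_2}&v_p(l)\text{ odd}.\end{cases}$$

Thus (9) is holomorphic in $t$ for $\Re z_2>0$. On $\Re t=\varepsilon$ it is $O((qX)^\varepsilon l_0^{-1/2})$. Since $(2^{1-2t}-1)\zeta(2t)$ is entire, we may move $t$ to this line. We then complete the sum over $q$, at a cost of $O(X^{1+\varepsilon}/Z)$ by (3).

For odd $p$, summing $\mu(q)q^{2t-2}$ over $q$ replaces $J_p$ by
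$$J_p-p^{2t-2}1_{p\nmid l}=(1-p^{2t-1})(1+p^{-1})\,B_{l,p}(-t,z_2).$$
This identity follows from $1+xp^{t-1/2}=(1-p^{2t-1})/(1-xp^{t-1/2})$. So the completed sum of (9) over $q$ equals
$$\frac4{\pi^2}\,\frac{B_l(-t,z_2)}{(1-2^{2t-1})\zeta(1-2t)}.$$
The functional equation of $\zeta$, with the duplication and reflection formulae, gives
$$\frac{C_1(t)}{2\pi^t}\,\frac{(2^{1-2t}-1)\zeta(2t)}{(1-2^{2t-1})\zeta(1-2t)}=\frac{(\pi/4)^t\sqrt\pi}{\Gamma(\frac12+t)\big(\cos\frac{\pi t}2-\nu\sin\frac{\pi t}2\big)}=\frac{\gamma(-t)}{\gamma(t)}.$$
The pole at $v=-\beta$ is handled in the same way. Up to admissible errors, the two poles therefore contribute
$$\frac1{2\pi i}\int_{(\varepsilon)}\big[R(-\alpha-u,\beta+u)+R(\alpha+u,-\beta-u)\big]\Omega(u)\frac{du}u.\tag{10}$$

**Step 5: combining the terms.** Add the expressions (4) and (10) for $(-\alpha,-\beta)$, and substitute $u\mapsto-u$ in the new integral. The two integrals combine into the difference of the integrals of (10) over $\Re u=\varepsilon$ and $\Re u=-\varepsilon$. The poles at $u=-\alpha$ and $u=-\beta$ are cancelled by $\Omega$. The pole at $u=0$ gives $R(-\alpha,\beta)+R(\alpha,-\beta)$. ∎

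## V. Mollified moments

Fix $0<\kappa<\frac12$. For smooth $w$ supported in $[-1,\kappa]$, define
$$M_d[w]=\sum_n\frac{\mu(n)\chi_d(n)}{\sqrt n}\,w\Big(\frac{\log n}N\Big).$$
Put
$$\phi_a(t)=\frac{\sinh at}a,\qquad V_1(a,b)=\int_0^{1/2}\phi_a\phi_b\,dt,\qquad V_2(a,b)=\int_{1/2}^1\phi_a\phi_b\,dt,$$
and
$$m(a,w)=w(0)\cosh\tfrac a2-w'(0)\phi_a(\tfrac12)=\int_0^\infty(w''-a^2w)(t)\,\phi_a(t+\tfrac12)\,dt .$$
The last equality is an integration by parts.

### A. The second moment

**Proposition 5.1.** *As $X\to\infty$,*
$$\big\langle\xi_d(\tfrac aN)M_d[w_1]\,\xi_d(\tfrac bN)M_d[w_2]\big\rangle\to m(a,w_1)m(b,w_2)+V_1(a,b)\int_0^\infty(w_1''-a^2w_1)(w_2''-b^2w_2)\,dt .$$
*The convergence is uniform for $a,b$ in compact subsets of $\mathbb C$ and for $w_1,w_2$ in bounded subsets of $C^\infty$.*

*Proof.* The product of the mollifiers is a sum $T(d)$ with $Y=X^{2\kappa}$ and coefficients $O(X^\varepsilon)$. So Proposition 4.1 applies with a power saving.

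Write $w(t)=\frac1{2\pi i}\int\hat w(c)e^{-ct}dc$, where $\hat w(c)=\int w(t)e^{ct}dt$. We integrate on $\Re c=r+1$, with $r$ as in Proposition 4.1. By the local estimates preceding (2), the sums over the mollifier variables then converge absolutely. Multiplying out the Euler product, the sum over $l$ in $R(z_1,z_2)$ becomes
$$\frac1{(2\pi i)^2}\iint\hat w_1(c_1)\hat w_2(c_2)\,\frac{\zeta(1+2z_1)\zeta(1+2z_2)\zeta(1+z_1+z_2)\zeta(1+y_1+y_2)}{\prod_{i,j=1}^2\zeta(1+z_i+y_j)}\,\mathcal A\;dc_1dc_2,\tag{11}$$
where $y_j=c_j/N$. Here $\mathcal A(z_1,z_2,y_1,y_2)$ is an Euler product which is bounded and continuous when all four real parts lie in $[-\frac1{10},\frac1{10}]$. Each of its factors equals 1 at the origin. The quotient in (11) is the arithmetic form of the symplectic ratios formula used in [1].

Each zeta factor in the numerator is $O(N)$. For $1/N\le\Re s\ll1/N$ we have $1/\zeta(1+s)\ll(1+N|s|)^2/N$. This follows from the pole at 1 when $|s|$ is small, and from the Euler product otherwise. There are four factors of each kind, so the powers of $N$ cancel:
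$$\text{the quotient in (11) is}\ \ll\prod_{i,j}(1+N|z_i|+|c_j|)^2.\tag{12}$$

Both sides of the proposition are entire in $a$ and $b$. By the maximum principle it suffices to treat $|a|=r/2$ and $|b|=r$, for each fixed $r\ge2$. Put $z_1=a'/N$ and $z_2=b'/N$, where $a'=\pm a$ and $b'=\pm b$. By (12) we may pass to the limit in (11), and the quotient tends to
$$\frac{\prod_j(c_j+a')(c_j+b')}{4a'b'(a'+b')(c_1+c_2)}.$$
Write $(c_1+c_2)^{-1}=\int_0^\infty e^{-(c_1+c_2)t}dt$ and $D=d/dt$. The limit of the average is then
$$\sum_{a',b'}\frac{e^{(a'+b')/2}}{4a'b'(a'+b')}\int_0^\infty(D-a')(D-b')w_1\cdot(D-a')(D-b')w_2\,dt .$$
With $g_1=(D-a')w_1$ and $g_2=(D-b')w_2$, the integral is
$$\int_0^\infty(g_1'-b'g_1)(g_2'-a'g_2)\,dt=\int_0^\infty(g_1'+a'g_1)(g_2'+b'g_2)\,dt+(a'+b')g_1(0)g_2(0).$$
Here $g_1'+a'g_1=w_1''-a^2w_1$ and $g_2'+b'g_2=w_2''-b^2w_2$. To finish, we use
$$\sum_{a',b'}\frac{e^{(a'+b')/2}}{4a'b'(a'+b')}=V_1(a,b),\qquad\sum_{a'}\frac{e^{a'/2}g_1(0)}{2a'}=-m(a,w_1),$$
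and the corresponding identity for $g_2$. ∎

### B. Zeros far from the central point

Fix a real smooth $Q$, supported in $[-1,\frac14]$ and equal to 1 on $[0,\frac18]$. We may assume $\kappa\ge\frac14$. Put
$$P_d(z)=L_d(z)\sum_n\frac{\mu(n)\chi_d(n)}{n^{1/2+z}}Q\Big(\frac{\log n}N\Big).$$

**Proposition 5.2.** *There is a constant $C$ such that, for $1/N\le\Re z\le2$ and $|\Im z|\le\Re z$,*
$$\langle|P_d(z)-1|^2\rangle^{1/2}\ll(N|z|)^Ce^{-N\Re z/32}.$$
*Consequently, the weighted proportion of $d$ for which $L_d$ has a zero in $[A/N,\frac12]$ tends to $0$ as $A\to\infty$, uniformly for large $X$.*

*Proof.* The mollifier here corresponds to $w(t)=e^{-Nzt}Q(t)$, for which $\hat w(c)=\hat Q(c-Nz)$. First let $z=1/N+i\tau$. There are three ranges.

- If $|\tau|\le1/N$, Proposition 5.1 gives $\langle|P_d|^2\rangle\ll1$.
- If $1/N\le|\tau|\le1$, Proposition 4.1 with $\alpha=z$ and $\beta=\bar z$, together with (11) and (12), gives $\langle|P_d|^2\rangle\ll(N|z|)^{2C}$ for some integer $C\ge1$.
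- If $|\tau|\ge1$, Cauchy–Schwarz and Lemma 3.1 give $\langle|P_d|^2\rangle\ll X^\varepsilon|z|$.

On $\Re z=2$ we have $P_d-1\ll X^{-1/8}$, because its Dirichlet series is supported on $n>X^{1/8}$.

Now regard $(P_d(z)-1)X^{z^2/64}(Nz)^{-C}$ as a holomorphic function of $z$ with values in $L^2(\langle\cdot\rangle)$. Its norm is $O(1)$ on $\Re z=1/N$ and $O(X^{-1/16})$ on $\Re z=2$. The three lines theorem gives the first assertion, since $|X^{z^2/64}|\ge1$ in the sector considered.

Suppose $2/N\le\sigma\le\frac12$ and $L_d$ vanishes in $[\sigma,\frac54\sigma]$. The sub-mean value inequality gives
$$1\le\frac{16}{\pi\sigma^2}\iint_{|z-\sigma|\le\sigma/2}|P_d(z)-1|^2 .$$
So the proportion of such $d$ is $O((N\sigma)^{2C}e^{-N\sigma/32})$. Summing over $\sigma=(5/4)^jA/N$ gives the second assertion. ∎

### C. The first moment

**Proposition 5.3.** *With the same uniformity as in Proposition 5.1, $\langle\xi_d(a/N)M_d[w]\rangle\to m(a,w)$.*

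*Proof.* Put $\Xi_d=\xi_d(a/N)M_d[w]$. Its mean square is bounded, by Proposition 5.1. Fix a large real $b$ and let $w_2(t)=e^{-bt}Q(t)$. Then
$$P_d(b/N)=(1+o(1))\,e^{-b/2}\xi_d(b/N)M_d[w_2],\qquad m(b,w_2)=e^{b/2}.$$
On $t\ge0$, the function $w_2''-b^2w_2=e^{-bt}(Q''-2bQ')$ is $O(be^{-b/8})$. Also $e^{-b/2}V_1(a,b)\ll1$. Proposition 5.1 therefore gives
$$\langle\Xi_dP_d(b/N)\rangle=m(a,w)+O(be^{-b/8})+o(1).$$
By Proposition 5.2 and Cauchy–Schwarz, replacing $P_d(b/N)$ by 1 costs $O(b^Ce^{-b/32})$. Let $X\to\infty$ and then $b\to\infty$. ∎

## VI. The real segment

### A. The choice of mollifier

Let $0\le\omega\le1$ be smooth with compact support in $(0,\frac12)$. For $t\ge-\frac12$ define
$$w_a(t)=\int_t^\infty\phi_a(s-t)\,\omega(s)\,\phi_a(s+\tfrac12)\,ds,$$
and cut it off smoothly on $[-1,-\frac12]$ by a fixed function. Then $w_a$ is supported in $[-1,\kappa]$ for some $\kappa<\frac12$. It is entire in $a$ and real for real $a$. For $t\ge0$,
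$$w_a''-a^2w_a=\omega(t)\phi_a(t+\tfrac12).$$

For real $a$ put $V(a)=V_1(a,a)+V_2(a,a)$. Direct integration shows that $V_1(a,a)/V(a)=\rho(a)$. Define the real function
$$E_d(a)=1-\frac{\xi_d(a/N)M_d[w_a]}{V(a)}.$$

The first and second moments of $\xi_d(a/N)M_d[w_a]$ are holomorphic in the shifts. By Propositions 5.1 and 5.3 they converge locally uniformly, so we may differentiate them with respect to the shifts. Let $X\to\infty$, and then let $\omega$ increase to 1 on $(0,\frac12)$. We find that $\langle E_d(a)E_d(b)\rangle$ tends to
$$\mathcal E(a,b)=\rho(a)\rho(b)+\frac{V_1(a,b)V_2(a,b)}{V(a)V(b)}.\tag{13}$$
The convergence is locally uniform and includes all derivatives. In particular $\mathcal E(a,a)=\rho(a)$.

### B. The variance of the derivative

For $a>0$ let
$$y(t)=\partial_a\log\phi_a(t)=t\coth(at)-1/a.$$
Give $[0,\frac12]$ and $[\frac12,1]$ the probability densities proportional to $\phi_a(t)^2$. Let $\mu_1,\mu_2$ be the means of $y$ on these two intervals, and let $\sigma_1^2,\sigma_2^2$ be its variances. Put $\Delta=\mu_2-\mu_1$, which is positive because $y$ is increasing.

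We have $V'/V=2\bar\mu$, where $\bar\mu=\rho\mu_1+(1-\rho)\mu_2$. Hence
$$\rho'=-2\rho(1-\rho)\Delta.\tag{14}$$
Since $\mu_1+\mu_2-2\bar\mu=-(1-2\rho)\Delta$, differentiating (13) gives
$$\partial_a\partial_b\mathcal E\big|_{b=a}=\rho'^2+\rho(1-\rho)\big(\sigma_1^2+\sigma_2^2+(1-2\rho)^2\Delta^2\big)=\rho(1-\rho)\big(\Delta^2+\sigma_1^2+\sigma_2^2\big).\tag{15}$$

**Lemma 6.1.** *For every $a>0$ we have $\sigma_1^2+\sigma_2^2\le\frac7{18}\Delta^2$.*

*Proof.* The function $y(t)$ is increasing and convex, with $y(0)=0$. On each interval, the density of the random variable $y$ is proportional to
$$\frac{\sinh^4x}{\sinh x\cosh x-x},\qquad x=at .$$
The derivative of this expression has the sign of $\sinh^3x+2\sinh x-2x\cosh x$. That function vanishes at 0 and has derivative $\sinh x\,(3\sinh x\cosh x-2x)>0$. So both densities are increasing.

A random variable with decreasing density on $[0,\ell]$ is a mixture of uniform variables on intervals $[0,s]$ with $s\le\ell$. If its mean is $\mu$, it follows that $\mu\le\ell/2$ and that its variance is at most $\frac23\ell\mu-\mu^2$.

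Put
$$p=y(\tfrac12)-\mu_1,\qquad B=\mu_2-y(\tfrac12),\qquad \ell=y(1)-y(\tfrac12).$$
Then $\Delta=B+p$, and convexity gives $y(\frac12)\le\ell$. Applying the observation to $y(1)-y$ on the second interval gives $\ell\le2B$ and
$$\sigma_2^2\le\tfrac13(\ell-B)(3B-\ell)\le\tfrac13B^2 .$$
Applying it to $y(\frac12)-y$ on the first interval gives $\sigma_1^2\le\frac43Bp-p^2$. Therefore
$$\sigma_1^2+\sigma_2^2\le\tfrac13B^2+\tfrac43Bp-p^2=\tfrac7{18}(B+p)^2-\tfrac1{18}(B-5p)^2.\qquad∎$$

Combining (14), (15) and the lemma, we obtain
$$\Big(\mathcal E(a,a)\,\partial_a\partial_b\mathcal E\big|_{b=a}\Big)^{1/2}\le\frac{5\sqrt2}6\,\rho\sqrt{1-\rho}\;\Delta=\frac{5\sqrt2}6\,\frac d{da}\sqrt{1-\rho(a)}.\tag{16}$$

### C. Proof of Theorem 3

Fix $A>a\ge0$. Suppose that $L_d(a_1/N)=0$ for some $a_1\in[a,A]$, so that $E_d(a_1)=1$. Integrate $(E_d^2)'$ from each endpoint to $a_1$, and average the two resulting inequalities. This gives
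$$1\le\tfrac12E_d(a)^2+\tfrac12E_d(A)^2+\int_a^A|E_d(b)E_d'(b)|\,db .$$
The right side is non-negative for every $d$. So the weighted proportion of $d$ with such a zero is at most
$$\tfrac12\langle E_d(a)^2\rangle+\tfrac12\langle E_d(A)^2\rangle+\int_a^A\langle E_d(b)^2\rangle^{1/2}\langle E_d'(b)^2\rangle^{1/2}db .$$
Let $X\to\infty$, and then let $\omega$ increase to 1. By (13) and (16), the upper limit of the proportion is at most
$$\frac{\rho(a)+\rho(A)}2+\frac{5\sqrt2}6\Big(\sqrt{1-\rho(A)}-\sqrt{1-\rho(a)}\Big).$$

Now let $A\to\infty$. Then $\rho(A)\to0$, and by Proposition 5.2 the proportion with a zero in $[A/N,\frac12]$ also tends to 0. This proves the bound of Theorem 3 for the weight $\Phi$.

Finally, choose $0\le\Phi\le1$ with $\check\Phi(1)$ arbitrarily close to 1. This removes the weight and proves Theorem 3, and hence Theorem 2. ∎

## VII. A check at the central point

At $a=0$ we have $\phi_0(t)=t$, so $V_1(0,0)=\frac1{24}$ and $V_2(0,0)=\frac7{24}$. In the limit taken above, Propositions 5.1 and 5.3 give
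$$\frac{\langle\xi_d(0)M_d[w_0]\rangle^2}{\langle\xi_d(0)^2M_d[w_0]^2\rangle}\to\frac{(7/24)^2}{(7/24)^2+(1/24)(7/24)}=\frac78 .$$
This agrees with Soundararajan's theorem [13]. Any proportion above $7/8$ in Theorem 2 would improve that theorem as well.

## References

1. E. Alvarez and N. C. Snaith, *Moments of the logarithmic derivative of characteristic polynomials from $SO(N)$ and $USp(2N)$*, arXiv:2003.05906.
2. R. C. Baker and H. L. Montgomery, *Oscillations of quadratic $L$-functions*, in Analytic Number Theory, Birkhäuser, 1990.
3. J. B. Conrey, P. J. Forrester and N. C. Snaith, *Averages of ratios of characteristic polynomials for the compact classical groups*, Int. Math. Res. Not. (2005).
4. S. Chowla, *The Riemann Hypothesis and Hilbert's Tenth Problem*, Gordon and Breach, 1965.
5. J. B. Conrey and N. C. Snaith, *Applications of the $L$-functions ratios conjectures*, Proc. London Math. Soc. 94 (2007).
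6. J. B. Conrey and K. Soundararajan, *Real zeros of quadratic Dirichlet $L$-functions*, Invent. Math. 150 (2002).
7. P. X. Gallagher, *The large sieve*, Mathematika 14 (1967).
8. D. R. Heath-Brown, *A mean value estimate for real character sums*, Acta Arith. 72 (1995).
9. O. Klurman, Y. Lamzouri and M. Munsch, *Sign changes of short character sums and real zeros of Fekete polynomials*, arXiv:2403.02195.
10. OpenAI, *The quasi-Riemann hypothesis*, preprint, 2026.
11. A. E. Özlük and C. Snyder, *On the distribution of the nontrivial zeros of quadratic $L$-functions close to the real axis*, Acta Arith. 91 (1999).
12. A. Selberg, *Contributions to the theory of Dirichlet's $L$-functions*, Skr. Norske Vid. Akad. Oslo (1946).
13. K. Soundararajan, *Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$*, Ann. of Math. 152 (2000).
14. P. Whittle, *Continuous generalizations of Tchebichev's inequality*, Theory Probab. Appl. 3 (1958).
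15. M. P. Young, *The first moment of quadratic Dirichlet $L$-functions*, Acta Arith. 138 (2009).
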